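\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{problem*}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}

\title[Galois groups of systems with bounded coefficients]{Galois groups of square polynomial systems with bounded integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Esterov, a reduced irreducible square system with indeterminate coefficients has symmetric Galois group. We prove an arithmetic counterpart for systems of large degree whose coefficients stay bounded. For every $n$ and every $H\geq H_0(n)$, a system of $n$ equations of degree $d$ in $n$ unknowns, with coefficients drawn independently and uniformly from $\{1,\dots,H\}$, has $d^n$ distinct roots and Galois group $S_{d^n}$ over $\Q$ with probability tending to one as $d\to\infty$. In particular, no coordinate of any root can be expressed by radicals. The result is unconditional. The main step is primitivity, which we prove with a $2$-adic auxiliary polynomial: among the systems that differ from a given one in a few coefficients, very few have a root whose field of definition contains a given number field other than $\Q$.
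\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be the $n$-dimensional algebraic torus, and let $\mathscr{A}=(A_1,\dots,A_n)$ be a tuple of finite sets of monomials. A general system $f_1=\dots=f_n=0$ with these supports has as many roots in $T$ as the mixed volume of $\mathscr{A}$, and the roots are permuted when the system travels around the $\mathscr{A}$-discriminant. Esterov proved that every permutation occurs if the tuple is reduced and irreducible \cite{Est}; the multivariate Abel--Ruffini theorem is a consequence (see also \cite{EG}). With this Galois theory in view, Pokidkin found the components of the discriminants of all square systems \cite{Pok}.

These results concern indeterminate coefficients, and they leave open whether the systems that one actually writes down have large Galois groups. Hilbert's irreducibility theorem gives an answer when the supports are fixed and the integer coefficients are drawn from a growing range. We study the opposite regime, in which the range is fixed and the degree grows.

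For $n=1$ this regime has a long history. Bary-Soroker and Kozma showed that a random polynomial with coefficients in $\{1,\dots,210\}$ is irreducible and that its Galois group contains the alternating group, with probability tending to one \cite{BSK}. Together with Koukoulopoulos, they treated all intervals of length at least $35$ \cite{BSKK}. Breuillard and Varj\'u handled general distributions under the Riemann hypothesis for Dedekind zeta functions \cite{BV}. Recently Kogler proved irreducibility unconditionally for the coefficients $0$ and $1$ \cite{Kog}; for recent work on the Galois group, see Blachar, Breuillard, and Kozma \cite{BBK}. In several variables, see \cite{BSK2} for a single random equation and \cite{KZ} for overdetermined systems. We know of no earlier determination of the Galois group for square systems with $n\geq2$, and we claim nothing new for $n=1$.

Throughout the paper, $\Phi=(f_1,\dots,f_n)$ is a system of polynomials of degree $d$ in $x_1,\dots,x_n$, its Jacobian determinant is $J$, and $N=d^n$. The \textit{roots} of $\Phi$ are the zeros of the homogenized system in $\PP^n$.

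\begin{defn}
A root, over any field, is \textit{regular} if it lies in $T$ and $J$ does not vanish at it, and \textit{irregular} otherwise. A system over $\Q$ is \textit{regular} if all its roots over $\overline{\Q}$ are regular. Such a system has exactly $N$ roots, and its \textit{Galois group} is the group of their permutations induced by $\mathrm{Gal}(\overline{\Q}/\Q)$.

A finitely supported probability measure $\mu$ on $\Z\setminus\{0\}$ is \textit{$H$-admissible} if its support contains $H$ consecutive integers and each parity class has mass at most $3/5$.
\end{defn}

For $H\geq4$, the uniform measures on $\{1,\dots,H\}$ and on $\{\pm1,\dots,\pm H\}$ are $H$-admissible.

\begin{thm}\label{main}
For every $n\geq1$ there is a number $H_0=H_0(n)$ with the following property. Let $\mu$ be an $H_0$-admissible measure, and let all the coefficients of $f_1,\dots,f_n$ be independent with law $\mu$. Then the probability that $\Phi$ is regular and has Galois group $S_N$ tends to one as $d\to\infty$.
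\end{thm}

\begin{cor}\label{radicals}
With probability tending to one, every coordinate of every root of $\Phi$ has degree $d^n$ over $\Q$ and cannot be expressed by radicals.
\end{cor}

Let us explain the difficulty. The method of \cite{BSK,BSKK} rests on the equidistribution of a random polynomial, reduced modulo primes, along sets as large as half of the set of its roots. Here each equation has only about $N/n!$ coefficients, so for $n\geq3$ it cannot be equidistributed along a set of $N/2$ points. Information of this kind therefore does not exclude, for instance, that the roots form two blocks defined over a quadratic field.

We exclude such blocks by comparing $\Phi$ with its \textit{neighbors}, the systems obtained by changing a few coefficients of $f_n$ by a fixed power of two. The roots of all neighbors lie on one curve, and they are $2$-adically close to the roots of $\Phi$. The roots whose fields of definition contain a given irrational algebraic integer turn out to lie on a small number of hypersurfaces of low degree (Theorem \ref{aux}). The saving is large enough to be summed over all number fields that could occur as subfields. The same theorem supplies the preliminary step of transitivity. Finally, a transposition comes from a prime at which the system meets the discriminant transversally.

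Several tools are borrowed. The auxiliary polynomial belongs to the tradition of Bombieri--Pila \cite{BP} and of its $p$-adic version by Heath-Brown \cite{HB}. Lemma \ref{sieve} adapts Poonen's sieve \cite{Poo,BK} to nonuniform coefficients. Lemma \ref{kneser} is an easy case of the linear Kneser theorem \cite{HLX}, and the use of cycles whose length has a large prime factor follows \L uczak and Pyber \cite{LP}. We also use an inequality of Hal\'asz \cite{Hal}, the height bound of Mart\'inez and Sombra \cite{MS}, and Couveignes's count of number fields \cite{Cou}.

Section \ref{s2} collects facts on reduction modulo a prime, and Section \ref{s3} produces a transposition. Section \ref{s4} describes the roots modulo two and shows that blocks must be large. Section \ref{s5} counts the possible subfields. The auxiliary polynomial is constructed in Section \ref{s6}, and Theorem \ref{main} is proved in Section \ref{s7}.

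\section{Reduction modulo a prime}\label{s2}

We fix $n$ and an $H$-admissible measure $\mu$ with $H\geq2$, and we always assume that $d$ is large in terms of $n$ and $\mu$. The constants $C_0,C_1,\dots$ depend on $n$ only. An event holds \textit{with high probability} (w.h.p.) if its probability tends to one as $d\to\infty$. The space of polynomials of degree at most $e$ is denoted by $V_e$. The \textit{degree} of a point is the degree of its residue field over the prime field. The $n+1$ coordinate points of $\PP^n$ are called \textit{vertices}.

For a prime $\ell$, let $\beta_\ell$ be the largest mass of a residue class modulo $\ell$. Let $\hat\mu$ be the Fourier transform of $\mu$ modulo $\ell$, and put $\gamma_\ell=\max_{c\neq0}|\hat\mu(c)|$. Then $\beta_\ell,\gamma_\ell<1$, and moreover $\beta_2\leq3/5$ and $\gamma_2\leq1/5$.

\begin{lem}\label{basic}
Let $R$ be a quotient of $\F_\ell[x_1,\dots,x_n]$, and let $f$ be one of the random polynomials.
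\begin{enumerate}
\item[(a)] The image of $V_e$ in $R$ has dimension at least $\min(e+1,\dim R)$. This holds over any field.
\item[(b)] If $h$ monomials of $V_d$ are linearly independent in $R$, then, given all the other coefficients, $f$ vanishes in $R$ with probability at most $\beta_\ell^h$.
\item[(c)] Suppose that $\dim R=k$, that the $x_i$ are invertible in $R$, and that $V_e$ spans $R$, where $1\leq e\leq d/2n$. Put $\tau=\lfloor d/2ne\rfloor^n$. Then $f$ takes each value in $R$ with probability $\ell^{-k}(1+\theta)$, where $|\theta|\leq(1+\ell\gamma_\ell^\tau)^k-1$.
\end{enumerate}
\end{lem}
\begin{proof}
If $V_j$ and $V_{j+1}$ have the same image, this image is stable under multiplication by the $x_i$ and equals $R$. This gives (a). In (b), at most one vector of residues of the $h$ coefficients makes $f$ vanish.

For (c), choose a monomial basis of $R$ in $V_e$. Multiplying it by $x^{(e+1)a}$ with $0\leq a_i<\lfloor d/2ne\rfloor$, we get $\tau$ disjoint monomial bases $\mathcal{B}_1,\dots,\mathcal{B}_\tau$ in $V_d$. By H\"older's inequality, the sum of the absolute values of the Fourier coefficients of the law of $f$ is at most
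\[
\sum_{\lambda\in R^\vee}\prod_{j=1}^{\tau}\prod_{y\in\mathcal{B}_j}|\hat\mu(\lambda(y))|\leq\Bigl(\sum_{c\in\F_\ell}|\hat\mu(c)|^\tau\Bigr)^k\leq(1+\ell\gamma_\ell^\tau)^k.
\]
The term $\lambda=0$ contributes $1$, and Fourier inversion finishes the proof.
\end{proof}

\begin{lem}\label{sieve}
For a fixed prime $\ell$ and a fixed $k_0\geq1$, the probability that $\Phi$ has an irregular root of degree greater than $k_0$ modulo $\ell$ is at most $C_0\ell^{-k_0}+o(1)$.
\end{lem}
\begin{proof}
Consider a torus orbit $O\subset\PP^n$ of dimension $j\geq1$. The restrictions of the equations to $O$ are independent random polynomials of degree $d$ in $j$ variables.

Let $z\in O$ be a closed point of degree $k\leq\log^2d$, with maximal ideal $\m$. By Lemma \ref{basic}(a,c), the restricted equations are uniformly distributed modulo $\m^2$, up to a factor $1+o(1)$ that is uniform in $z$. If $j<n$, then $z$ is a root with probability $(1+o(1))\ell^{-nk}$. If $j=n$, then $J(z)=0$ with probability at most $3\ell^{-k}$, and $z$ is an irregular root with probability at most $3\ell^{-(n+1)k}$. In both cases the expected number of irregular roots of degree $k$ in $O$ is at most $3\ell^{-k}$. Summation over $k>k_0$ gives the main term. Taking one point of $T$ of degree $\lfloor\log^2d\rfloor$, we also see that $J\neq0$ modulo $\ell$ w.h.p.

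For larger degrees, condition on the coefficients of the monomials that are not $\ell$th powers in the coordinates of $O$. For $j=n$ this determines $J$ modulo $\ell$, which we may assume to be nonzero. Put $Y_0=\{J=0\}\subset T$ if $j=n$, and $Y_0=O$ otherwise, so that $\dim Y_0\leq n-1$. Let $Y_i=Y_{i-1}\cap\{f_i=0\}$. By B\'ezout's inequality, each $Y_i$ has at most $nd^{n+1}$ irreducible components.

Let $Y$ be a component of $Y_{i-1}$ other than a point of degree at most $\log^2d$. The Frobenius map is injective on $\F_\ell[Y]$. So, by Lemma \ref{basic}(a), at least $\log^2d$ of the $\ell$th-power monomials of $V_d$ are independent on $Y$. By Lemma \ref{basic}(b), w.h.p.\ $f_i$ vanishes on no such $Y$. Then every component of $Y_i$ is a point of degree at most $\log^2d$ or has dimension at most $n-1-i$. Since $Y_n$ contains all the irregular roots in $O$, none of them has degree greater than $\log^2d$.
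\end{proof}

Denote by $N'$ the number of regular roots of $\Phi$ over $\overline{\F}_2$.

\begin{lem}\label{tight}
For every $\varepsilon>0$ there is a number $b$ such that $N-N'\leq b$ with probability at least $1-\varepsilon$ for all large $d$.
\end{lem}
\begin{proof}
Suppose that no irregular root modulo $2$ has degree greater than $k_0$. Then the set of roots is finite, and $N-N'$ is the total multiplicity of the irregular ones. By Lemma \ref{sieve}, it suffices to show that the multiplicity at one fixed closed point $z$ is bounded in probability.

The expansions of $f_1,\dots,f_n$ converge in law to independent elements of the completed local ring at $z$. If $z$ is a vertex, the limits are power series with independent coefficients of law $\mu$ modulo $2$. Otherwise the limit law is the Haar measure: expand in the coordinates that vanish at $z$, and apply Lemma \ref{basic}(c) to the coefficients of this expansion. In both cases a nonmaximal prime ideal has measure zero, because infinitely many monomials are independent modulo this ideal. Hence the limits almost surely form a system of parameters. For each $b$, the condition that an $n$-tuple has colength at most $b$ depends only on its class modulo $\m^{b+1}$. So the probability of this condition converges, and the limit tends to one as $b\to\infty$.
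\end{proof}

\section{Transpositions and roots of bounded degree}\label{s3}

Fix $k_0$ and a finite set $\mathcal{L}$ of odd primes that divide no element of the support of $\mu$. The vertices are never roots modulo these primes. Let $\mathcal{P}$ be the set of all the other closed points of degree at most $k_0$ of the spaces $\PP^n_{\F_\ell}$, $\ell\in\mathcal{L}$. For $z\in\mathcal{P}$ lying in $T$, put $R_z=\Z[x]/\m_z^3$, where $\m_z\ni\ell$ is the maximal ideal of $z$. For the remaining $z$, let $R_z$ be the residue field. On each torus orbit we dehomogenize by one fixed nonvanishing coordinate.

\begin{lem}\label{indep}
The image of $f_i$ in $\prod_{z\in\mathcal{P}}R_z$ converges in law to the uniform distribution.
\end{lem}
\begin{proof}
Let $\chi$ be a nontrivial additive character of the product. For $I\subseteq\{0,\dots,n\}$, let $R_I$ be the product of the $R_z$ over the points whose nonzero coordinates are indexed by $I$. Choose a maximal $I$ such that $\chi$ is nontrivial on $R_I$; then $|I|\geq2$. On a homogeneous monomial that involves exactly the variables from $I$, the value of $\chi$ depends only on the image in $R_I$. The Laurent monomials of the orbit generate the finite ring $R_I$ additively, and their images are periodic in the exponents. So the number of monomials of degree $d$ on which $\chi\neq1$ tends to infinity. The support of $\mu$ contains two consecutive integers, so each such monomial contributes to the expectation of $\chi(f_i)$ a factor whose modulus is bounded away from $1$.
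\end{proof}

\begin{prop}\label{transp}
With high probability, $\Phi$ is regular and its Galois group contains a transposition. For every fixed $m_0$, w.h.p.\ no root of $\Phi$ has degree at most $m_0$ over $\Q$.
\end{prop}
\begin{proof}
Call $z\in T(\F_\ell)$ a \textit{fold} if two conditions hold. First, $f_1,\dots,f_{n-1}$ vanish at $z$ and have independent differentials, so that they define a formal curve with ring $\Z_\ell[[t]]$. Second, $f_n$ restricts to a series $a_0+a_1t+a_2t^2+\cdots$ with
\[
\ell\mid a_0,\qquad\ell^2\nmid a_0,\qquad\ell\mid a_1,\qquad\ell\nmid a_2.
\]
These are conditions modulo $\m_z^3$. Let $E_\ell$ be the event that exactly one point of $\mathcal{P}$ in characteristic $\ell$ is an irregular root, and that this point is a fold.

Under the uniform distribution, each of the $(\ell-1)^n$ points of $T(\F_\ell)$ is a fold with probability $\ell^{-n-1}(1-O(1/\ell))$. The expected number of irregular roots is $O(1/\ell)$ uniformly in $k_0$, by the computation in Lemma \ref{sieve}. By Lemma \ref{indep}, the events $E_\ell$ are therefore asymptotically independent, with limit probabilities at least $1/(2\ell)$ when $\ell$ is large in terms of $n$. Choose $\mathcal{L}$ with $\sum_{\ell\in\mathcal{L}}1/\ell$ large, and then choose $k_0$ large. By Lemma \ref{sieve}, with probability as close to one as we wish, there is a prime $\ell$ modulo which the only irregular root is a fold.

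The fold has multiplicity two, so there are $N-2$ regular roots modulo $\ell$. Each of them lifts to a unique root over $\overline{\Q}_\ell$, and this root is unramified. By Weierstrass preparation, the roots above the fold correspond to the two zeros of an Eisenstein quadratic polynomial. Thus $\Phi$ has exactly $N$ distinct roots, all in $T$, and it is regular. The inertia group at $\ell$ acts on the roots through a transposition.

A root of degree at most $m_0$ reduces to a root of degree at most $m_0$ modulo every prime. Take $k_0=m_0$. The limit probability that there is no such root modulo $\ell$ is $\prod_z(1-\ell^{-n\deg z})\geq\exp(-4m_0)$. These events are asymptotically independent for $\ell\in\mathcal{L}$, and $\mathcal{L}$ can be arbitrarily large.
\end{proof}

\section{Roots modulo two}\label{s4}

In this section polynomials are reduced modulo $2$. Put
\[
e=\Bigl\lfloor\frac{d}{10n\lceil(\log N)^{1/n}\rceil}\Bigr\rfloor,\qquad M=\dim V_e.
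\]
Then $M\leq N$ and $N/M=O_n(\log N)$. A closed point of $T_{\F_2}$ is \textit{free} if $V_{2e}$ spans its residue field. An irreducible closed subset of $\A^n_{\F_2}$ is \textit{wide} if no nonzero element of $V_e$ vanishes on it.

\begin{lem}\label{kneser}
Let a domain $R$ be a quotient of $\F_2[x]$, and let the image $U$ of $V_e$ have dimension $h$.
\begin{enumerate}
\item[(a)] If $\dim R<2h$, then $V_{2e}$ spans $R$.
\item[(b)] If $V_{2e}$ does not span $R$, then its image has dimension at least $3h/2$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The ring $R$ is a finite field. For a nonzero functional $\lambda$, the bilinear form $\lambda(yy')$ is nondegenerate, so it cannot vanish on $U\times U$.

(b) Suppose that the image has dimension less than $3h/2$. Then $\dim(aU\cap a'U)>h/2$ for all nonzero $a,a'\in U$. So for every quotient $y=a/a'$, the space $\{u\in U\mid yu\in U\}$ has dimension greater than $h/2$. For two quotients $y,y'$ these spaces share a nonzero element $u$, and hence $y+y'=(yu+y'u)/u$ and $y/y'=yu/(y'u)$ are again quotients. Thus the quotients form a field with fewer than $2^{2h}$ elements. This field contains $U$, hence $R$, and (a) gives a contradiction.
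\end{proof}

\begin{lem}\label{wide}
With high probability, all components of $\{f_1=\dots=f_{n-1}=0\}\subset\A^n_{\F_2}$ are wide curves, and all roots in $T_{\F_2}$ of degree less than $M$ are free.
\end{lem}
\begin{proof}
Put $X_i=\{f_1=\dots=f_i=0\}$. Suppose that all components of $X_{i-1}$ are wide and of dimension $n-i+1$, which is true for $i=1$. There are at most $N$ of them. By Lemma \ref{basic}(b), w.h.p.\ $f_i$ vanishes on none of them.

Let $Y$ be an irreducible subset of codimension one in $X_{i-1}$, and let $h$ be the dimension of the image of $V_e$ in $\F_2[Y]$. Call $Y$ \textit{bad} if $\log^2d\leq h<M$ and $V_{2e}$ does not span $\F_2[Y]$. Fix $h$ and a subspace of $V_e$ of dimension $h+1$. Some nonzero element of this subspace vanishes on $Y$, and it vanishes on no component of $X_{i-1}$. By B\'ezout's inequality, there are at most $2^{h+1}N$ bad sets with this $h$. By Lemmas \ref{kneser}(b) and \ref{basic}(b), $f_i$ vanishes on a given one with probability at most $(3/5)^{3h/2}$. Since $2(3/5)^{3/2}<0.93$, w.h.p.\ $f_i$ vanishes on no bad set.

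If $\dim Y>0$, then $h\geq e+1$ and $V_{2e}$ does not span $\F_2[Y]$, so $Y$ is bad or wide. This proves the induction step for $i<n$. For $i=n$, a point of $T$ of degree in $[\log^2d,M)$ is bad or free, and a point of smaller degree is free by Lemma \ref{basic}(a).
\end{proof}

\begin{lem}\label{moments}
A free point of degree $k<M$ is a root with probability $2^{-nk}(1+O(N^{-1/2}))$. Two distinct free points of degrees $k,k'<M$ are both roots with probability $2^{-n(k+k')}(1+O(N^{-1/2}))$. The number of free points of degree $k$ is at most $2^{nk}/k$, and it equals $(1-o(1))2^{nk}/k$ uniformly for $N^{0.3}\leq k<M$.
\end{lem}
\begin{proof}
The ideal of a free point $z$ is generated by its elements of degree at most $2e+1$, because these elements reduce every polynomial to $V_{2e}$. So, for another free point $z'$, some element of $V_{2e+1}$ vanishes at $z$ but not at $z'$. It follows that $V_{5e}$ spans the product of the two residue fields. Apply Lemma \ref{basic}(c) with $5e$ in place of $e$. Here $\tau\geq\log N$ and $\gamma_2^\tau\leq N^{-1.6}$, which gives the first two claims.

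Let $z\in\F_{2^k}^n$. If the values of $V_e$ at $z$ form a space of dimension at most $k/2$, then $z$ is a zero of a nonzero element of a fixed subspace of $V_e$ of dimension $\lfloor k/2\rfloor+1$. The proportion of such $z$ is at most $2^{k/2+1}e\,2^{-k}=o(1)$. Every other $z$ with nonzero coordinates generates $\F_{2^k}$ and is free by Lemma \ref{kneser}(a).
\end{proof}

Denote by $\omega$ the number of closed points that are regular roots modulo $2$.

\begin{prop}\label{cycles}
The following statements hold with high probability.
\begin{enumerate}
\item[(a)] $\omega\leq C_1\log N$.
\item[(b)] There are primes $q\in[N^{0.3},N^{0.35}]$ and $p\leq N^{0.05}$ with $p\nmid d$, and a closed point of degree $pq$ that is a regular root modulo $2$. No other such point has degree less than $M$ and divisible by $q$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider a set of free points of degrees less than $M$, and put $\lambda=\sum_z2^{-n\deg z}$. By Lemma \ref{moments}, $\lambda\leq1+\log N$, and the number of roots in the set has mean $(1+o(1))\lambda$ and variance $O(\lambda)$. By Chebyshev's inequality and Lemma \ref{wide}, w.h.p.\ at most $2\log N$ closed points of $T$ of degree less than $M$ are roots. At most $N/M$ closed points of larger degree are regular roots. This proves (a).

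For the free points of degrees $pq$ as in (b), we have $\lambda=(1+o(1))\sum1/q\cdot\sum1/p$. The first sum tends to $\log(7/6)$. The second tends to infinity, since the primes dividing $d$ would contribute only $O(\log\log\log d)$. So w.h.p.\ one of these points is a root, and it is regular by Lemma \ref{sieve}. Finally, the expected number of pairs of free roots whose degrees are less than $M$ and share a prime factor $q\geq N^{0.3}$ is $O(\sum_qq^{-2}\log^2N)=o(1)$.
\end{proof}

\begin{cor}\label{blocks}
With high probability, $\Phi$ is regular and its roots admit no Galois-invariant partition into blocks of a common size $t$ with $1<t<N^{0.3}$.
\end{cor}
\begin{proof}
We may assume that $\Phi$ is regular, that $N-N'<N^{0.3}$, and that Proposition \ref{cycles}(b) holds. Let $\sigma\in\mathrm{Gal}(\overline{\Q}_2/\Q_2)$ lift the Frobenius automorphism. Each closed point that is a regular root modulo $2$ gives a cycle of $\sigma$ whose length is its degree. The remaining cycles are shorter than $q$.

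Suppose that the cycle of length $pq$ meets $k$ blocks. They are permuted cyclically, and each contains $pq/k\leq t<q$ points of the cycle, so $q\mid k$. Their union has $tk\leq N^{0.75}<M$ points, and all cycles in it have lengths divisible by $k$. By the uniqueness in (b), the union is a single cycle. Thus $tk=pq$ and $t\mid p$. Since $t\mid d^n$ and $p\nmid d$, we get $t=1$.
\end{proof}

\section{Heights and subfields}\label{s5}

For an affine point $z$ and an absolute value $v$, put $\|z\|_v=\max(1,|z_1|_v,\dots,|z_n|_v)$. Let $\mathrm{ht}(z)$ be the corresponding absolute logarithmic Weil height, and let $\|f\|_1$ be the sum of the absolute values of the coefficients of $f$. We quote two results. The first is the bound displayed after Theorem 1.1 of \cite{MS}, for $\PP^n$ with the canonical metric.

\begin{thm}[Mart\'inez--Sombra \cite{MS}]
For integer polynomials $f_1,\dots,f_n$ of degree at most $d$, the heights of the isolated roots in $T(\overline{\Q})$ sum to at most $d^{n-1}\sum_i\log\|f_i\|_1$.
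\end{thm}

\begin{thm}[Couveignes \cite{Cou}]\label{couv}
There is an absolute constant $c$ such that, for $r\geq c$ and $X\geq1$, there are at most $r^{cr\log^3r}X^{c\log^3r}$ isomorphism classes of number fields of degree $r$ and absolute discriminant at most $X$.
\end{thm}

Our polynomials satisfy $\|f_i\|_1\leq d^{n+1}$. So the roots of a regular system satisfy
\begin{equation}\label{height}
\sum_z\mathrm{ht}(z)\leq n(n+1)\,d^{n-1}\log d.
\end{equation}

We also need the Bezoutian. Write $f_i(x)-f_i(y)=\sum_jb_{ij}(x,y)(x_j-y_j)$ with integer polynomials $b_{ij}$ of degree less than $d$, and put $B=\det(b_{ij})$. For distinct affine roots $z,z'$ over any field,
\begin{equation}\label{bez}
B(z,z)=J(z),\qquad B(z,z')=0.
\end{equation}

\begin{lem}\label{rootdisc}
Let $\Phi$ be regular with transitive Galois group, and let $z$ be a root. Then every subfield $K$ of $\Q(z)$ satisfies $|\mathrm{disc}\,K|^{1/[K:\Q]}\leq d^{C_2}$.
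\end{lem}
\begin{proof}
The root discriminant does not decrease in extensions, so let $K=\Q(z)$. Let $v$ be a place above a prime $\ell$, with different $\mathfrak{d}_v$. Choose a standard affine chart $x_j=1$ of $\PP^n$ in which $z$ is $v$-integral. Let $J_j$ and $\sum_ka_k(x)b_k(y)$ be the Jacobian and the Bezoutian in this chart, where $a_k,b_k$ are integer polynomials. For $\theta\in\mathfrak{d}_v^{-1}$, the identities \eqref{bez} give
\[
J_j(z)\,\theta=\sum_ka_k(z)\,\mathrm{Tr}_{K_v/\Q_\ell}(b_k(z)\theta),
\]
which is integral. Hence $J_j(z)\in\mathfrak{d}_v$. By Euler's identity, $J_j(z)=\pm z_j^{1-n(d-1)}J(z)$, where $z_0=1$. So $|J(z)|_v\leq\|z\|_v^{nd}|\mathfrak{d}_v|_v$. At an archimedean place, $|J(z)|_v\leq d^{n(n+2)}\|z\|_v^{nd}$. The product formula now yields
\[
\tfrac1N\log|\mathrm{disc}\,K|\leq n(n+2)\log d+nd\,\mathrm{ht}(z).
\]
All $N$ roots have the same height, so $d\,\mathrm{ht}(z)\leq n(n+1)\log d$ by \eqref{height}.
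\end{proof}

\begin{prop}\label{fields}
For $2\leq r\leq N$ there are sets $\mathcal{K}_r$ of algebraic integers of degree $r$, depending only on $n$ and $d$, with the following properties.
\begin{enumerate}
\item[(a)] $|\mathcal{K}_r|\leq N^{C_3r\log^3(2r)}$, and all conjugates of the elements of $\mathcal{K}_r$ have modulus at most $d^{C_3}$.
\item[(b)] In the setting of Lemma \ref{rootdisc}, every subfield $K\neq\Q$ of $\Q(z)$ contains a conjugate of an element of $\mathcal{K}_r$ for some $r\leq[K:\Q]$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the fields of degree $r$ and root discriminant at most $d^{C_2}$ whose only proper subfield is $\Q$. Put $Y=4d^{C_2}$. By Minkowski's theorem in van der Corput's form, such a field has at least $(Yd^{-C_2/2})^r>2Y+1$ integers whose conjugates all have modulus at most $Y$. One of them is irrational and hence generates the field. Let $\mathcal{K}_r$ consist of one such generator for each isomorphism class. Its size is bounded by Theorem \ref{couv} for $r\geq c$, and by the number of possible minimal polynomials for $r<c$. For (b), take a minimal subfield of $K$ other than $\Q$.
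\end{proof}

\section{The auxiliary polynomial}\label{s6}

This section is deterministic. Fix a system $\Phi$ with coefficients in the support of $\mu$, and a power $Q\geq2$ of two. Put
\[
\Gamma=\{f_1=\dots=f_{n-1}=0\}\subset\A^n_{\Q},\qquad w=\lfloor d/\log^2d\rfloor.
\]

\begin{defn}
An \textit{$s$-neighbor} of $\Phi$ is a regular system $(f_1,\dots,f_{n-1},f_n+Qu)$ with coefficients in the support of $\mu$, where $u$ is an integer polynomial with $\deg u\leq w$ and $\|u\|_1\leq s$.
\end{defn}

All neighbors share the curve $\Gamma$ and the reduction modulo $2$, and hence the numbers $N'$ and $\omega$.

\begin{thm}\label{aux}
Let $\alpha$ be an algebraic integer of degree $r$, $1\leq r\leq N$, whose conjugates have modulus at most $d^{C_3}$. Suppose that $N'\geq0.99N$ and that $\Gamma$ is a geometrically irreducible curve. For $s\geq1$, let $\mathcal{Z}$ be the set of roots $z$ of $s$-neighbors of $\Phi$ such that $\alpha\in\Q(z)$ and the degree $m=[\Q(z):\Q]$ satisfies
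\[
m\geq101(N-N'),\qquad rN/m\geq2,\qquad s\leq Q^{rN/(5m)}.
\]
Then $|\mathcal{Z}|\leq(r+1)^\omega N^2$.
\end{thm}
\begin{proof}
\textit{Labellings.} Let $\bar z$ be a regular root over $\overline{\F}_2$, and let $\OO_{\bar z}$ be the ring of integers of the unramified extension of $\Q_2$ with residue field $\F_2(\bar z)$. By Hensel's lemma, there is a unique vector $x_{\bar z}(t)\in\OO_{\bar z}[[t]]^n$ such that $x_{\bar z}(0)$ reduces to $\bar z$ and
\[
f_1(x_{\bar z}(t))=\dots=f_{n-1}(x_{\bar z}(t))=0,\qquad f_n(x_{\bar z}(t))=t.
\]
Each neighbor has exactly one root above $\bar z$. Since $f_n=-Qu$ at this root, it equals $x_{\bar z}(t_0)$ for some $t_0\in Q\OO_{\bar z}$.

Choose one representative $\bar z$ for each of the $\omega$ closed points, and let $z\in\mathcal{Z}$. There is at most one embedding $\sigma\colon\Q(z)\to\overline{\Q}_2$ such that $\sigma(z)$ reduces to $\bar z$. If it exists, give $\bar z$ the label $\alpha_{\bar z}=\sigma(\alpha)\in\OO_{\bar z}$. Otherwise leave $\bar z$ unlabelled. The labels are conjugates of $\alpha$, so there are at most $(r+1)^\omega$ labellings. We show that at most $N^2$ points of $\mathcal{Z}$ produce a given one.

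Fix a labelling that occurs, and let $k$ be the sum of the degrees of the labelled points. Every $z$ with this labelling satisfies $m-(N-N')\leq k\leq m$, so $k\leq m\leq1.01k$. Put
\[
\nu=rN'/k,\qquad D=\lceil\log^2d\rceil,\qquad\kappa=\lfloor1.1\nu D\rfloor-1.
\]
Then $\nu\geq0.99\,rN/m\geq1.98$ and $s\leq Q^{\nu/4}$.

\textit{Construction.} By \eqref{bez}, the polynomials $B(x,\bar z)$ span all the functions on the set of regular roots over $\overline{\F}_2$. So there is a set $\mathcal{B}$ of $N'$ monomials of degree at most $nd$ that are linearly independent on this set. Consider the integer polynomials
\[
P(y,x)=\sum_{l=0}^{r-1}\sum_{i=0}^{D-1}\sum_{x^a\in\mathcal{B}}c_{l,i,a}\,y^lf_n(x)^ix^a.
\]
We require that, for every labelled $\bar z$ and every $j<\kappa$, the coefficient of $t^j$ in $P(\alpha_{\bar z},x_{\bar z}(t))$ lie in $Q^{\kappa-j}\OO_{\bar z}$. These conditions define a subgroup of index at most
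\[
Q^{k\kappa(\kappa+1)/2}\leq Q^{0.605\,k\nu^2D^2}.
\]
On the other hand, count the integer vectors with $0\leq c_{l,i,a}\leq Q^{\nu D}(Qs)^{-i}$. The logarithm to base $Q$ of their number is at least
\[
rN'\Bigl(\nu D^2-\frac{D^2}{2}\Bigl(1+\frac\nu4\Bigr)\Bigr)=k\nu D^2\Bigl(\frac{7\nu}{8}-\frac12\Bigr)>0.605\,k\nu^2D^2,
\]
because $\nu\geq1.98$. By the pigeonhole principle, some nonzero vector with $|c_{l,i,a}|\leq Q^{\nu D}(Qs)^{-i}$ satisfies all the conditions. Fix the corresponding $P$.

\textit{Vanishing.} Let $z\in\mathcal{Z}$ have the given labelling, and put $\eta=P(\alpha,z)\in\Q(z)$. We have $f_n(z)=-Qu(z)$ and $nd+Dw\leq(n+2)d$. Therefore
\[
|\eta|_v\leq
\begin{cases}
rDN\,d^{C_3r}\,Q^{\nu D}\,\|z\|_v^{(n+2)d}&\text{if $v$ is archimedean,}\\
\|z\|_v^{(n+2)d}&\text{otherwise.}
\end{cases}
\]
Moreover, $k$ embeddings $\sigma\colon\Q(z)\to\overline{\Q}_2$ send $z$ above a labelled point or one of its Frobenius conjugates. For them $\|\sigma(z)\|_2=1$, and the congruences give $|\sigma(\eta)|_2\leq Q^{-\kappa}$. If $\eta\neq0$, the product formula yields
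\[
k\kappa\log Q\leq m\nu D\log Q+m\log(rDNd^{C_3r})+(n+2)d\,m\,\mathrm{ht}(z).
\]
By \eqref{height}, applied to the neighbor, the last two terms are $O_n(rN\log d)$. But
\[
k\kappa-m\nu D\geq(1.09-1.01)k\nu D=0.08\,rN'D,
\]
and $D\geq\log^2d$. This is a contradiction for large $d$. Hence $P(\alpha,z)=0$.

\textit{Counting zeros.} Suppose that $P(\alpha,x)$ vanishes on $\Gamma$. Since $\Gamma$ is defined over $\Q$, the same holds for all $r$ conjugates of $\alpha$. So the coefficient of each power of $y$ in $P$ vanishes on $\Gamma$. One of these coefficients has the form $\sum_if_n^ig_i$, where the $g_i$ are integer combinations of $\mathcal{B}$, not all zero. Substituting $x_{\bar z}(t)$, we get $\sum_it^ig_i(x_{\bar z}(t))=0$ for every regular root $\bar z$ over $\overline{\F}_2$. Thus the first nonzero $g_i$ vanishes at all the points $x_{\bar z}(0)$. Dividing it by its content and reducing modulo $2$, we contradict the choice of $\mathcal{B}$.

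Since $\Gamma$ is an irreducible curve of degree at most $d^{n-1}$, the polynomial $P(\alpha,x)$ has at most $d^{n-1}(D+n)d\leq N^2$ zeros on it.
\end{proof}

\section{The Galois group}\label{s7}

We prove Theorem \ref{main} by induction on $n$. Choose $C_4$ so that the integers $s_r=\lceil C_4r\log^3(2r)\rceil$ satisfy
\begin{equation}\label{sr}
s_r/10\geq C_3r\log^3(2r)+C_1\log(r+1)+2+r\qquad(r\geq1).
\end{equation}
Then choose a power $Q$ of two such that
\begin{equation}\label{Q}
\log Q\geq5n,\qquad s_1\leq Q^{2/5},\qquad s_r\leq Q^{r/5}\quad(r\geq2).
\end{equation}
This number depends only on $n$. Put $H_0(n)=\max(Q+1,H_0(n-1))$, where $H_0(0)=2$, and let $\mu$ be $H_0(n)$-admissible.

\begin{lem}\label{curve}
With high probability, $\Gamma$ is a geometrically irreducible curve.
\end{lem}
\begin{proof}
For $n=1$, it is the affine line. Let $n\geq2$, and let $\tilde\Gamma\subset\PP^n$ be defined by the first $n-1$ homogenized equations. Their restrictions to $x_n=0$ and to $x_0=0$ are random square systems in $n-1$ variables. By induction, w.h.p.\ both are regular and have symmetric Galois groups. Then $\tilde\Gamma$ is a curve that meets $x_n=0$ transversally, at affine points. Its geometric components induce a Galois-invariant partition of these points, and the symmetric group preserves only the trivial partitions. So $\tilde\Gamma$ is geometrically irreducible or a union of lines.

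To exclude lines, condition on the coefficients of the monomials not divisible by $x_0x_n$. A line in $\tilde\Gamma$ joins a root of the first restricted system to a root of the second, so there are at most $d^{2n}$ candidates. On each of them, the $d-1$ monomials $x_0^ix_n^{d-i}$ with $0<i<d$ are linearly independent. So $f_1$ vanishes on some candidate with probability at most $d^{2n}(3/5)^{d-1}$.
\end{proof}

Choose an integer $c$ such that $c$ and $c+Q$ lie in the support of $\mu$. We can sample each coefficient in two steps. With a fixed positive probability, we declare it \textit{flexible} and draw it uniformly from $\{c,c+Q\}$. Otherwise we draw it from a suitable complementary law.

Let $\mathcal{F}$ be the set of monomials of degree at most $w$ whose coefficients in $f_n$ are flexible. Condition on $\mathcal{F}$ and on all the coefficients of $\Phi$ except those of $f_n$ at $\mathcal{F}$. Then $\Phi$ is uniformly distributed on a set of $2^{|\mathcal{F}|}$ systems, which we call a \textit{cube}. The curve $\Gamma$ and the reduction modulo $2$ are constant on a cube.

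\begin{defn}
Fix an integer $b$ and an integer $m_0\geq\max(101b,4n(C_1+3))$. A cube is \textit{good} if
\begin{enumerate}
\item[(a)] $\Gamma$ is a geometrically irreducible curve;
\item[(b)] $N-N'\leq b$, $\omega\leq C_1\log N$, and the conclusion of Lemma \ref{wide} holds;
\item[(c)] $|\mathcal{F}|\geq N^{0.9}$, and $\mathcal{F}$ contains all the monomials of $x_1^{(m_0+1)j}V_{m_0}$ for at least $\sqrt d$ values of $j$.
\end{enumerate}
\end{defn}

Condition (c) holds w.h.p.\ by the law of large numbers. By Lemmas \ref{tight}, \ref{wide}, \ref{curve} and Proposition \ref{cycles}, for every $\varepsilon>0$ we can choose $b$ so that the cube is good with probability at least $1-\varepsilon$ for large $d$. So it suffices to work with good cubes.

\begin{lem}\label{sep}
Let $z$ be a root of degree at least $N/\log d$ of a regular system in a good cube. Then no nonzero rational polynomial of degree at most $w$ vanishes at $z$. In particular, $z$ is a root of no other system in the cube.
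\end{lem}
\begin{proof}
Scale such a polynomial to have coprime integer coefficients. Its reduction modulo $2$ is nonzero and vanishes at no fewer than $N/\log d-b$ regular roots. Since $w\leq e$, it vanishes on no component of the curve in Lemma \ref{wide}. So it has at most $wd^{n-1}\leq N/\log^2d$ zeros on this curve, a contradiction.
\end{proof}

\begin{lem}\label{sphere}
Let $1\leq s\leq N^{0.8}$. If every Hamming sphere of radius $s$ in a good cube contains at most $X$ marked systems, then the proportion of marked systems in the cube is at most $XN^{-s/10}$.
\end{lem}
\begin{proof}
Every system lies on exactly $\binom{|\mathcal{F}|}{s}\geq(|\mathcal{F}|/s)^s\geq N^{s/10}$ spheres. Sum over the centers.
\end{proof}

\begin{prop}\label{trans}
With high probability, $\Phi$ is regular and its Galois group is transitive.
\end{prop}
\begin{proof}
A regular system with intransitive group has a root of degree $m\leq N/2$. By Proposition \ref{transp}, we may assume that $m>m_0$. Fix a good cube. We apply Theorem \ref{aux} with $\alpha=0$ and $r=1$, where it gives $|\mathcal{Z}|\leq N^{C_1\log2+2}$.

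First mark the regular systems that have a root with $N/\log d\leq m\leq N/2$. Theorem \ref{aux} applies with $s=s_1$, by \eqref{Q}. By Lemma \ref{sep}, each sphere of radius $s_1$ contains at most $|\mathcal{Z}|$ marked systems. By Lemma \ref{sphere} and \eqref{sr}, their proportion in the cube is at most $1/N$.

Now let $m_0<m<N/\log d$. Then $Q^{N/(5m)}\geq N\geq|\mathcal{F}|$. So Theorem \ref{aux} applies with $s=N$ to the whole cube, and at most $N^{C_1+2}$ points $z$ occur as such roots. Fix one of them. By Lemma \ref{basic}(a) and condition (c), the set $\mathcal{F}$ contains $\tau\geq\sqrt d$ disjoint groups of $m_0$ monomials such that the values at $z$ within each group are independent over $\Q$. Choose a linear map $\Q(z)\to\Q^{m_0}$ that keeps each group independent and sends the numbers $Qz^a$ to integer vectors $v_a$. Condition on the coefficients outside these groups. As in \cite{Hal}, Fourier inversion and H\"older's inequality bound the probability of $f_n(z)=0$ by
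\[
\int_{[0,1]^{m_0}}\prod_a|\cos\pi\langle\theta,v_a\rangle|\,d\theta\leq\Bigl(\int_0^1|\cos\pi\theta|^\tau\,d\theta\Bigr)^{m_0}\leq\tau^{-m_0/2}\leq N^{-C_1-3}.
\]
Here we used that each group of vectors defines a measure-preserving endomorphism of $(\mathbb{R}/\Z)^{m_0}$. Summing over $z$, we again get a proportion of at most $1/N$.
\end{proof}

\begin{thm}\label{prim}
With high probability, $\Phi$ is regular and its Galois group is primitive.
\end{thm}
\begin{proof}
By Proposition \ref{trans} and Corollary \ref{blocks}, it remains to treat the regular systems whose group is transitive and preserves a partition into at least $2$ and at most $N^{0.7}$ blocks. The field of a root then has a subfield of degree between $2$ and $N^{0.7}$. By Proposition \ref{fields}, the system has a root $z$ with $\alpha\in\Q(z)$, for some $\alpha\in\mathcal{K}_r$ with $2\leq r\leq N^{0.7}$.

Fix a good cube and such an $\alpha$. Mark the regular systems with transitive group that have a root $z$ with $\alpha\in\Q(z)$. Here $m=N$, so Theorem \ref{aux} applies with $s=s_r$, by \eqref{Q}. By Lemma \ref{sep}, every sphere of radius $s_r$ contains at most $N^{C_1\log(r+1)+2}$ marked systems. Since $s_r\leq N^{0.8}$, Lemma \ref{sphere} applies. By \eqref{sr}, the proportion of systems marked for at least one $\alpha$ is at most
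\[
\sum_{2\leq r\leq N^{0.7}}N^{C_3r\log^3(2r)}\,N^{C_1\log(r+1)+2}\,N^{-s_r/10}\leq\sum_{r\geq2}N^{-r}=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{radicals}]
By Jordan's theorem, a primitive permutation group that contains a transposition is the symmetric group. So Theorem \ref{main} follows from Theorem \ref{prim} and Proposition \ref{transp}, and the induction is complete.

By Lemma \ref{sep}, w.h.p.\ no coordinate $z_j$ of a root $z$ is rational. By primitivity, $\Q(z_j)=\Q(z)$. The normal closure of this field has group $S_N$, which is not solvable for $N\geq5$.
\end{proof}

\section*{Conclusion}

Theorem \ref{main} shows that coefficients of bounded size suffice to realize the generic Galois group in every dimension. Two restrictions remain. First, Section \ref{s7} needs two values of the coefficients that differ by a large power of two, so the coefficients $\pm1$ are not covered. Second, the supports are dilated simplices. This is used in the sieve along the boundary, in Lemma \ref{rootdisc}, and in the induction of Lemma \ref{curve}.

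\begin{problem*}
Extend Theorem \ref{main} to all nonconstant finitely supported laws on $\Z\setminus\{0\}$, and to the supports formed by the lattice points of the dilates of an arbitrary irreducible tuple of lattice polytopes.
\end{problem*}

\end{document}
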